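\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\title[Images of Gaussian Fields]{Images of Gaussian Random Fields\\ under a Three-Point Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\dimh}{\dim_{_\mathscr{H}}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\C}{\mathrm{Cap}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\begin{abstract}
Let $X$ be a Gaussian random field in $\R^d$ with i.i.d.\ coordinates, indexed by any compact set that is doubling in the canonical metric. We assume only that two increments with a common endpoint decorrelate, at a logarithmic rate, as the ratio of their sizes grows. This is automatic when the variogram obeys the triangle inequality. For every non-random compact set $F$ we show the following:\\
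\indent(1) The mean volume of $X(F)$, and the probability that $X(F)$ contains a given point, are comparable to the $d$-dimensional capacity of $F$ in the canonical metric. This solves Kahane's problem for the whole class.\\
\indent(2) If $F$ has dimension greater than $d$ in that metric, then $X(F)$ has interior points almost surely.\\
\indent No Markov property, stationarity, or local nondeterminism is assumed. In particular, both results hold for white noise indexed by an arbitrary doubling family of sets; the Brownian sheet is the case of rectangles. Item (1) comes from a converse to the second-moment method that uses only finitely many moments. Item (2) comes from a Littlewood--Offord estimate for long linear relations among the values of the field. Neither result survives a bi-Lipschitz change of the canonical metric.
\end{abstract}
\maketitle\tableofcontents

\section{Introduction}

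Let $X=\{X(t)\}_{t\in T}$ be a centered Gaussian random field in $\R^d$ whose coordinates $X_1,\ldots,X_d$ are independent and identically distributed. The only structure on $T$ is the canonical metric
\begin{equation}
 \delta(s,t)=\left(\E\left[(X_1(s)-X_1(t))^2\right]\right)^{1/2},
\end{equation}
and points at distance zero are identified. We assume throughout that $(T,\delta)$ is compact and \emph{doubling}: every ball can be covered by $K$ balls of half the radius. By Dudley's theorem $X$ then has a continuous version, and we work with that version. Balls $B(t,r)$ are closed. Balls and the Hausdorff dimension $\dimh$ refer to $\delta$. The capacity of a compact set $F\subseteq T$ is
\begin{equation}
 \C(F)=\Big[\inf_{\mu\in\mathscr P(F)}I(\mu)\Big]^{-1},
 \quad\text{where}\quad
 I(\mu)=\iint\frac{\mu(ds)\,\mu(dt)}{\delta(s,t)^d},
\end{equation}
and $\mathscr P(F)$ is the set of probability measures on $F$.

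A Fourier argument of Kahane (1985) shows that if $\C(F)>0$, then the Lebesgue measure $\lambda_d(X(F))$ is positive. \emph{Kahane's problem} is to decide whether the converse holds. Hawkes (1977) proved the converse for Brownian motion. Khoshnevisan (1999) proved it for the two-parameter Brownian sheet, and Khoshnevisan and Xiao (2007) for any number of parameters. Lee and Xiao (2025) give a space-time version for the sheet. These proofs rest on the Markov property or on commuting filtrations.

Without such structure, the published necessary conditions for general $F$ are in terms of Hausdorff measure; see Kahane (1985) and Erraoui and Hakiki (2021). When $F$ is a cube, critical cases have been settled by the covering arguments of Talagrand (1998), Dalang, Mueller and Xiao (2017), and Hakiki, Lee and Xiao (2026). Some hypothesis is certainly needed. If $d=1$ and $X(t)=tZ$ with $Z$ standard normal, then $[0,1]$ has capacity zero and its image is an interval.

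We show that a hypothesis on the angles of thin triangles suffices. For $y\ge1$ let
\begin{equation}
 \omega(y)=\sup\left|\mathrm{Corr}\left(X_1(s)-X_1(t)\,,\,X_1(u)-X_1(t)\right)\right|,
\end{equation}
where the supremum is over all $s,t,u\in T$ with $\delta(u,t)\ge y\,\delta(s,t)>0$, and $\sup\varnothing=0$. Our \emph{three-point condition} is that for some $\kappa>0$,
\begin{equation}\label{eq:three}
 \omega(y)\le K(\log y)^{-\kappa}\qquad\text{for all }y\ge2.
\end{equation}
It holds whenever $\delta^p$ satisfies the triangle inequality for some $p>1$; see Proposition~\ref{pr:examples}.

\begin{theorem}\label{th:volume}
Assume \eqref{eq:three}. There is a constant $A=A(d,K,\kappa)$ such that for every non-random compact set $F\subseteq T$,
\begin{equation}
 (2\pi)^{d/2}\,\C(F)\le\E\left[\lambda_d(X(F))\right]\le A\,\C(F).
\end{equation}
Moreover, $\lambda_d(X(F))$ is a.s.\ positive if $\C(F)>0$, and a.s.\ zero otherwise.
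\end{theorem}

There is a companion result for level sets. Let $\phi_r$ denote the centered normal density on $\R^d$ with covariance $r^2\,\mathrm{Id}$, and let $\s(t)^2=\E[X_1(t)^2]$.

\begin{theorem}\label{th:level}
Assume \eqref{eq:three}. There is a constant $A=A(d,K,\kappa)$ such that for every $x\in\R^d$ and every compact set $F\subseteq T$ with $\s=\min_{t\in F}\s(t)>0$,
\begin{equation}
 A^{-1}\s^d\min_{t\in F}\phi_{\s(t)}(x)^2\;\C(F)
 \le\P\{x\in X(F)\}\le A\,\s^{-d}\,\C(F).
\end{equation}
\end{theorem}

Next we ask when $X(F)$ has interior points. Kaufman (1975) proved for Brownian motion that $\dimh F>d$ is enough. Pitt (1978) and Kahane (1985) treated fractional Brownian motion, and Shieh and Xiao (2006) treated strongly locally nondeterministic fields with stationary increments. For the Brownian sheet the statement was conjectured by Mountford (1989). It was proved by Khoshnevisan and Xiao (2007), who introduced sectorial local nondeterminism for the purpose. Wu and Xiao (2007) carried that method over to fractional Brownian sheets. In each case one starts from a lower bound on conditional variances that is special to the field at hand. The next theorem needs no such input, and no rate for $\omega$.

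\begin{theorem}\label{th:interior}
Suppose that $\omega(y)\to0$ as $y\to\infty$. Let $F\subseteq T$ be a non-random Borel set with $\dimh F>d$. Then a compact subset of $F$ carries a probability measure $\mu$ such that $\mu\circ X^{-1}$ a.s.\ has a H\"older-continuous density. Consequently, $X(F)$ has interior points a.s.
\end{theorem}

The threshold is sharp. Indeed, $X$ is H\"older continuous in $\delta$ of every order less than one, so $X(F)$ is Lebesgue-null when $\dimh F<d$.

The Brownian sheet is white noise evaluated on rectangles, and the order structure of the rectangles is central to its potential theory. Our theorems show that the shape of the sets plays no role in the answer.

\begin{corollary}\label{co:sets}
Let $\mathscr W$ be an $\R^d$-valued white noise on a measure space with control measure $m$. Let $\mathscr A$ be a family of sets of finite measure that is compact and doubling in the metric $m(U\triangle V)$. Then $\{\mathscr W(U):U\in\mathscr A\}$ has positive Lebesgue measure a.s.\ if some $\mu\in\mathscr P(\mathscr A)$ satisfies
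\begin{equation}
 \iint m(U\triangle V)^{-d/2}\,\mu(dU)\,\mu(dV)<\infty,
\end{equation}
and it has measure zero a.s.\ otherwise. It has interior points a.s.\ if the Hausdorff dimension of $\mathscr A$ in that metric exceeds $d/2$.
\end{corollary}

This follows at once, because $\delta(U,V)^2=m(U\triangle V)$ is a metric. For the same reason the theorems apply to fractional Brownian motion of index $H\in(0,1)$ over any compact doubling metric space on which it exists. They also apply to fields with stationary increments and a regularly varying variogram of index in $(0,2)$, whatever the spectral measure. One such field is the random Weierstrass function
\begin{equation}
 X_1(t)=\sum_{k\ge0}2^{-kH}\left(Z_k\cos 2^kt+Z_k'\sin 2^kt\right),\qquad 0\le t\le 1,
\end{equation}
with i.i.d.\ standard normal coefficients. By lacunarity, its restriction to any interval determines the whole path. Our proofs therefore cannot rely on randomness that is left over after part of the path has been observed.

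Here is the idea behind the upper bounds. Suppose that a measure $\mu$ has potential greater than one on $F$. If $X(t)$ is near $x$, then the points around $t$ should produce some $\mu$-local time at $x$. The Markov property lets one say this at a first hitting time. We say it only at non-random times, but we show that it fails at $j$ consecutive resolutions with probability $O(j^{-q})$ for every $q$. A sum over the first successful resolution then absorbs all exceptional times. The use of large sojourns to bound the size of an image goes back to Talagrand (1998).

The paper is arranged as follows. Section~2 verifies \eqref{eq:three} for the examples above. Section~3 develops its geometric consequences, and Section~4 contains the main moment inequality. Section~5 proves Theorems~\ref{th:volume} and~\ref{th:level}, and Section~6 proves Theorem~\ref{th:interior}. Section~7 examines the need for our hypotheses.

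The letter $A$ stands for positive finite constants that may change from line to line. In Sections 4 and 5 they depend only on $(d,K,\kappa)$ and on the exponents $p$ and $q$ that appear there.

\section{The Three-Point Condition}

From now on we identify $t\in T$ with the vector $X_1(t)$ in the Hilbert space $L^2(\P)$. Thus $\delta(s,t)=\|s-t\|$, $\s(t)=\|t\|$, and correlations are cosines of angles. We write $P_V$ for the orthogonal projection onto a subspace $V$.

\begin{proposition}\label{pr:examples}
In each of the following cases $\omega(y)=O(y^{-c})$ for some $c>0$, and so \eqref{eq:three} holds.
\begin{enumerate}
\item For some $p>1$, $\delta^p$ satisfies the triangle inequality.
\item $X$ is the restriction to a cube $T\subset\R^N$ of a field with stationary increments, and $\delta(s,t)$ is comparable to $\gamma(|s-t|)$ on $T$. Here $\gamma$ is continuous, increasing, and regularly varying at zero with index $H\in(0,1)$.
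\end{enumerate}
\end{proposition}

\begin{proof}
(1) We may decrease $p$ so that $p\le2$. Let $r=\|s-t\|\le R=\|u-t\|$. Then $|\,\|u-s\|^p-R^p|\le r^p$, and hence $|\,\|u-s\|^2-R^2|\le4R^2(r/R)^p$. Since $2\langle s-t,u-t\rangle=r^2+R^2-\|u-s\|^2$, we obtain $\omega(y)\le3y^{1-p}$.

(2) Let $m$ be the spectral measure. The usual truncation inequality gives $m\{|\xi|>1/z\}\le A\gamma(z)^2$ for $z\le\operatorname{diam}T$. Since $H<1$, summation over dyadic bands gives $\int_{|\xi|\le1/z}|\xi|^2\,m(d\xi)\le A\gamma(z)^2/z^2$. Let $a=|s-t|\le b=|u-t|$ and $z=\sqrt{ab}$. Split $X_1$ into two independent parts at frequency $1/z$, and count any linear term as low frequency. The Cauchy--Schwarz inequality, applied to each part, yields
\[
 |\langle s-t,u-t\rangle|\le A\gamma(a)\gamma(z)+A\,\frac az\,\gamma(z)\gamma(b).
\]
Divide by $\gamma(a)\gamma(b)$ and apply Potter's bounds.
\end{proof}

In case (2), a cube has zero capacity exactly when $\int_{0}r^{N-1}\gamma(r)^{-d}\,dr$ diverges. Thus Theorem~\ref{th:level} contains the polarity test conjectured by Hakiki, Lee and Xiao (2026), without their nondeterminism assumption.

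\section{Aligned Shells and Conditional Variances}

In this section we assume only that $\omega(y)\to0$. The \emph{shells} around $t\in T$ are the sets
\[
 \{s\in T:\ 2^{-k-1}<\|s-t\|\le2^{-k}\},\qquad k\in\mathbf Z.
\]
A shell around $t$ is \emph{$\e$-aligned} with a linear subspace $V$ if it contains a point $s$ with $\|P_V(s-t)\|>\e\|s-t\|$.

\begin{lemma}\label{lem:shells}
Let $m\ge1$ and $\e\in(0,1)$. The number of shells around $t$ that are $\e$-aligned with $V$ is bounded, uniformly over $t\in T$ and subspaces $V$ of dimension at most $m$. Under \eqref{eq:three} it is at most $A(m,K,\kappa)\,\e^{-2-2/\kappa}$.
\end{lemma}

\begin{proof}
Choose $y\ge2$ with $\omega(y)\le\e^2/(2m)$. Sort the shells by the residue of $k$ modulo $\lceil\log_2y\rceil+1$. Suppose one class contains $\ell$ aligned shells, and let $e_1,\ldots,e_\ell$ be the corresponding unit vectors $(s-t)/\|s-t\|$. Their Gram matrix has norm at most $1+\ell\omega(y)$. Summing over an orthonormal basis of $V$ gives
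\[
 \ell\e^2\le\sum_i\|P_Ve_i\|^2\le m(1+\ell\omega(y))\le m+\ell\e^2/2.
\]
So there are at most $2m\e^{-2}(\log_2y+2)$ aligned shells in all. Under \eqref{eq:three} we can take $\log y=(2mK/\e^2)^{1/\kappa}$.
\end{proof}

The next result says that $m$ observations can predict $X$ well only near a bounded number of points. It takes the place of sectorial local nondeterminism, where the centers are the grid points generated by the observed times. It is related to the fact that only boundedly many points of a snowflake metric space embed isometrically in $\R^m$; see Le Donne, Rajala and Walsberg (2018).

\begin{proposition}\label{pr:centers}
For every $m$ there is an integer $N_m$ with the following property. For every affine subspace $V$ of dimension at most $m$ there are $c_1,\ldots,c_{N_m}\in T$ such that
\begin{equation}\label{eq:centers}
 \dist(s,V)\ge\tfrac14\min_i\|s-c_i\|\qquad\text{for all }s\in T.
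\end{equation}
Under \eqref{eq:three}, $N_m$ depends only on $(m,K,\kappa)$.
\end{proposition}

\begin{proof}
First consider a finite subset of $T$. Go through its points in order of increasing $\dist(s,V)$. Select $s$ if $\dist(s,V)<\frac14\|s-c\|$ for all previously selected $c$. With the selected points as centers, \eqref{eq:centers} holds on the finite set.

Two distinct selected points $c,c'$ both lie within $\frac14\|c-c'\|$ of $V$. Hence $\|P_{V-V}(c-c')\|>\frac12\|c-c'\|$. By Lemma~\ref{lem:shells}, there is a uniform bound $\ell$ on the number of shells around a selected point that contain other selected points.

We claim that a finite set with this property has at most $K^{4\ell}$ elements. This is clear when $\ell=0$. If the set has diameter $R>0$, divide it into at most $K^4$ pieces of diameter at most $R/8$. Every point has another point at distance at least $R/2$, and the shell of that second point misses the piece of the first. So each piece has the property with $\ell-1$, and the claim follows by induction.

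Finally, apply this to increasing finite sets with dense union, and pass to a subsequence along which the centers converge.
\end{proof}

It follows that for every finite measure $\nu$ on $T$, every Borel function $\rho\ge0$, and every $b>0$,
\begin{equation}\label{eq:subspace}
 \int\frac{\nu(ds)}{(\dist(s,V)+\rho(s))^b}
 \le4^bN_m\,\sup_{c\in T}\int\frac{\nu(ds)}{(\|s-c\|+\rho(s))^b}.
\end{equation}
We will combine this with the following formula for the Gram determinant:
\begin{equation}\label{eq:gram}
 \Delta(v_1,\ldots,v_n)=\prod_{a=1}^n\dist\big(v_a,\operatorname{span}(v_1,\ldots,v_{a-1})\big)^2.
\end{equation}

\section{A Moment Inequality}

Given that $X(t)$ is near $x$, the smoothed local time at $x$ concentrates around the potential at $t$, provided that this potential is spread over many shells. The following makes this precise.

\begin{proposition}\label{pr:moment}
Assume \eqref{eq:three}, and put $\beta=1/(4+2/\kappa)$. Let $t\in T\setminus\{0\}$, $r>0$, $n\ge1$, and $x\in\R^d$. Let $\nu$ be a finite measure on $\{s\in T:\|s-t\|\ge r\}$, and let $\rho$ be a positive Borel function. Suppose that for all $c\in T$ and all shells $\Sigma$ around $t$,
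\begin{equation}\label{eq:spread}
 \int\frac{\nu(ds)}{(\|s-c\|+\rho(s))^d}\le n,\qquad
 \int_\Sigma\frac{\nu(ds)}{(\|s-c\|+\rho(s))^d}\le1.
\end{equation}
Define
\[
 L=\int\phi_{\rho(s)}(X(s)-x)\,\nu(ds),\qquad
 \overline L=\int\frac{(2\pi)^{-d/2}\,\nu(ds)}{(\|s-t\|^2+\rho(s)^2+r^2)^{d/2}}.
\]
Then for every even integer $p\ge2$,
\begin{equation}\label{eq:moment}
 \E\left[\phi_r(X(t)-x)\,(L-\overline L)^p\right]\le A\,\|t\|^{-d}\,n^{p(1-\beta)}.
\end{equation}
\end{proposition}

\begin{proof}
The hypotheses persist when $n$ is increased. So we may assume that $\e=n^{-\beta}$ is smaller than a constant that depends on $p$.

\emph{Expansion.} Adjoin orthonormal vectors $\xi_0,\ldots,\xi_p$ that are orthogonal to $T$. Given $s_1,\ldots,s_p$, put
\[
 v_0=t+r\xi_0,\qquad v_a=s_a+\rho(s_a)\xi_a-v_0,\qquad e_a=v_a/\|v_a\|\qquad(1\le a\le p).
\]
For $S\subseteq\{1,\ldots,p\}$, let $\Delta_S$ be the Gram determinant of $(v_a)_{a\in S}$, and let $\Delta^0_S$ be the one with $v_0$ included. The mean of $\phi_r(X(t)-x)\prod_{a\in S}\phi_{\rho(s_a)}(X(s_a)-x)$ is the density at $(x,0,\ldots,0)$ of the Gaussian vectors indexed by $v_0$ and $(v_a)_{a\in S}$. Also, $\overline L=(2\pi)^{-d/2}\int\|v_a\|^{-d}\,\nu(ds_a)$. Hence the left side of \eqref{eq:moment} equals $(2\pi)^{-d(p+1)/2}\int\Psi\,d\nu^p$, where
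\begin{equation}
 \Psi=\sum_S(-1)^{|S|}G(S),\qquad
 G(S)=(\Delta^0_S)^{-d/2}\exp\Big(-\frac{|x|^2\Delta_S}{2\Delta^0_S}\Big)\prod_{a\notin S}\|v_a\|^{-d}.
\end{equation}
Every term is integrable, by the bound \eqref{eq:onestep} below.

\emph{Sorting the indices.} Fix $s_1,\ldots,s_p$. Starting from the empty list, we build an ordered list $J$ of indices by two rules.
\begin{enumerate}
\item If an unlisted $e_a$ has a projection of norm greater than $\e$ on the span of $v_0$ and the listed vectors, append $a$ and call it \emph{tied}.
\item If not, and two distinct unlisted indices satisfy $|\langle e_a,e_b\rangle|>\e$, append $a$. Then append $b$, which is now tied in the sense of (1).
\end{enumerate}
Stop when neither rule applies, and let $I$ be the set of unlisted indices. At least half of the members of $J$ are tied. We claim that
\begin{equation}\label{eq:Psi}
 |\Psi|\le A\,\e^{|I|}\,(\Delta^0_J)^{-d/2}\prod_{a\in I}\|v_a\|^{-d}.
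\end{equation}

Fix $S\subseteq J$. Project the vectors $(e_a)_{a\in I}$ onto the orthogonal complement of $v_0$ and $(v_a)_{a\in S}$, and write their Gram matrix as $\mathrm{Id}+M$. Define $\widetilde M$ in the same way, but without $v_0$. Because neither rule applies, all entries of $M$ and $\widetilde M$ have modulus at most $2\e$. For $z\in\mathbf C^I$ let
\[
 h(z)=\det(\mathrm{Id}+\operatorname{diag}(z)M),\qquad
 \tilde h(z)=\det(\mathrm{Id}+\operatorname{diag}(z)\widetilde M).
\]
If $U\subseteq I$, then $\Delta^0_{S\cup U}=\Delta^0_S\,h(\1_U)\prod_{a\in U}\|v_a\|^2$, and likewise for $\Delta_{S\cup U}$ with $\tilde h$. Therefore
\[
 G(S\cup U)=f(\1_U)\,(\Delta^0_S)^{-d/2}\prod_{a\notin S}\|v_a\|^{-d},\qquad
 f=h^{-d/2}\exp\Big(-\frac{|x|^2\Delta_S}{2\Delta^0_S}\cdot\frac{\tilde h}{h}\Big).
\]
There is $b=b(p)>0$ such that $|h-1|\le\frac12$ and $|\tilde h-1|\le\frac12$ on the polydisc of radius $b/\e$. We may assume $b/\e\ge2$. On this polydisc $\operatorname{Re}(\tilde h/h)>0$, so $f$ is analytic and $|f|\le2^{d/2}$. Cauchy's estimate gives
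\[
 \Big|\sum_{U\subseteq I}(-1)^{|U|}f(\1_U)\Big|
 =\Big|\int_{[0,1]^I}\Big(\prod_{a\in I}\partial_a\Big)f(z)\,dz\Big|\le A\e^{|I|}.
\]
By \eqref{eq:gram}, $\Delta^0_J\le\Delta^0_S\prod_{a\in J\setminus S}\|v_a\|^2$. Summing over $S\subseteq J$ proves \eqref{eq:Psi}.

\emph{Integration.} The number of possible lists, together with their tied members, depends only on $p$. Fix one of them. We integrate \eqref{eq:Psi} while keeping only the constraints that define the ties. Each such constraint involves one variable and its predecessors in the list.

Each variable in $I$ contributes at most $An$, by \eqref{eq:spread} with $c=t$. Now factor $\Delta^0_J$ by \eqref{eq:gram}, and integrate the variables of $J$ from last to first. For $a\in J$, let $V$ be the span of $v_0$ and the earlier $v_b$, and let $V'$ be the span of $t$ and the earlier $s_b$. Then $\dist(v_a,V)^2\ge\dist(s_a,V')^2+\rho(s_a)^2$. So \eqref{eq:subspace} and \eqref{eq:spread} give
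\begin{equation}\label{eq:onestep}
 \int\frac{\nu(ds_a)}{\dist(v_a,V)^d}\le An,\qquad
 \int_\Sigma\frac{\nu(ds_a)}{\dist(v_a,V)^d}\le A
\end{equation}
for every shell $\Sigma$ around $t$. If $a$ is tied, then
\[
 \e\|s_a-t\|\le\e\|v_a\|<\|P_Vv_a\|\le\|P_{V'}(s_a-t)\|+r.
\]
Thus either $r\le\|s_a-t\|<2r/\e$, or $s_a$ lies in a shell that is $(\e/2)$-aligned with $V'$. By Lemma~\ref{lem:shells}, this confines $s_a$ to at most $A\e^{-2-2/\kappa}=An\e^2$ shells. A tied variable therefore contributes at most $An\e^2$.

Altogether the integral is at most $A\|v_0\|^{-d}n^p\e^{|I|}\e^{|J|}\le A\|t\|^{-d}(n\e)^p$.
\end{proof}

We also need an estimate for the image of a single ball. It uses the bridge decomposition of Khoshnevisan and Xiao (2007).

\begin{lemma}\label{lem:ball}
For all $s\in T\setminus\{0\}$, $R>0$, $u\ge0$, and $x\in\R^d$,
\[
 \P\left\{x\in X(B(s,5R)),\ |X(s)-x|>uR\right\}\le A\,(R/\|s\|)^d\,e^{-u^2/A}.
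\]
\end{lemma}

\begin{proof}
The field $Y(t)=X(t)-\langle t,s\rangle\|s\|^{-2}X(s)$ is independent of $X(s)$ and vanishes at $s$. Its canonical metric is at most $\delta$. By doubling and the inequalities of Dudley and Borell, $Y^*=R^{-1}\sup_{B(s,5R)}|Y|$ satisfies $\P\{Y^*>k\}\le Ae^{-k^2/A}$.

If $x\in X(B(s,5R))$, then $|X(s)-x|\le R\,(Y^*+5|X(s)|/\|s\|)$. Suppose also that $kR<|X(s)-x|\le(k+1)R$. Then $Y^*>k/2$ or $|X(s)|>k\|s\|/10$. We use independence in the first case and the density of $X(s)$ in the second. This bounds the probability by $A((k+1)R/\|s\|)^de^{-k^2/A}$. Sum over the integers $k\ge\lfloor u\rfloor$.
\end{proof}

\section{Proof of Theorems \ref{th:volume} and \ref{th:level}}

The hypotheses pass to subsets, with $K$ replaced by $K^2$. So we may assume that $T=F$.

\subsection{First Part}
The lower bounds follow standard lines. Let $\mu\in\mathscr P(F)$ have finite energy. By Plancherel's theorem, $\mu\circ X^{-1}$ a.s.\ has a density $l_\mu$, and $\E\int l_\mu^2=(2\pi)^{-d/2}I(\mu)$. The Cauchy--Schwarz inequality gives $\lambda_d(X(F))\ge1/\int l_\mu^2>0$. Jensen's inequality then yields the lower bound in Theorem~\ref{th:volume}.

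For Theorem~\ref{th:level}, let $F'$ be the closed set where $\int\|s-\cdot\|^{-d}\mu(ds)\le2I(\mu)$, and let $\nu$ be the restriction of $\mu$ to $F'$. Then $\nu(F)\ge\frac12$. Comparing any $c\in F$ with its nearest point in $F'$ shows that $\int\|s-c\|^{-d}\nu(ds)\le2^{d+1}I(\mu)$. Let
\[
 L_\e=\frac{\nu\{s:|X(s)-x|\le\e\}}{\lambda_d\{y:|y|\le\e\}}.
\]
Then $\liminf_{\e\to0}\E L_\e\ge\frac12\min_F\phi_{\s(t)}(x)$. By \eqref{eq:subspace} and \eqref{eq:gram},
\[
 \E[L_\e^2]\le\iint\Delta(s,t)^{-d/2}\,\nu(ds)\,\nu(dt)\le A\s^{-d}I(\mu).
\]
Now use $\P\{L_\e>0\}\ge(\E L_\e)^2/\E[L_\e^2]$ and let $\e\to0$. Since $X(F)$ is compact, the lower bound follows.

\subsection{Second Part: Step 1}
We first reduce the upper bounds to a single inequality.

The upper bound of Theorem~\ref{th:level} implies that of Theorem~\ref{th:volume}. Indeed, let $Z$ be an independent standard normal vector. The field $X+RZ$ has the same canonical metric as $X$, so
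\[
 \E\int_{X(F)}\phi_R(y)\,dy=\P\{0\in X(F)+RZ\}\le AR^{-d}\,\C(F).
\]
Multiply by $R^d$ and let $R\to\infty$.

Next let $b>\C(F)$. The classical Fekete--Leja construction gives a finitely supported measure $\mu$ on $F$, of mass $b$, such that
\begin{equation}\label{eq:potential}
 \int\|s-t\|^{-d}\,\mu(ds)>1\qquad\text{for every }t\in F.
\end{equation}
To see this, suppose there is no such measure. Then we can choose $t_1,t_2,\ldots\in F$ successively with $\sum_{i\le n}\|t_{n+1}-t_i\|^{-d}\le n/b$. Hence $\sum_{i\ne k\le n}\|t_i-t_k\|^{-d}\le n^2/b$. By truncating the kernel, we see that any weak limit of the empirical measures has energy at most $1/b$. This contradicts $b>\C(F)$.

Fix such a measure $\mu$, and fix $x\in\R^d$. It remains to prove that
\begin{equation}\label{eq:goal}
 \P\{x\in X(F)\}\le A\s^{-d}\mu(F).
\end{equation}

\subsection{Step 2}
This step is deterministic. For $t\in F$ and $r>0$ define
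\begin{equation}
 W(t,r)=1-\int\frac{\mu(ds)}{(\|s-t\|+r)^d},\qquad
 \Theta(t,r)=r\,\partial_rW(t,r)=\int\frac{d\cdot r\,\mu(ds)}{(\|s-t\|+r)^{d+1}}.
\end{equation}
The function $W(t,\cdot)$ increases strictly to one. By \eqref{eq:potential}, it is negative near zero. Put $W_+=\max(W,0)$, and call $D=1/W_+\in(1,\infty]$ the \emph{depth}. The triangle inequality gives
\begin{equation}\label{eq:move}
 D(s,r)\ge D(t,r+\|s-t\|)\qquad\text{for all }s,t\in F,\ r>0.
\end{equation}

Let $\eta=2^{-d-4}$. We say that a ball $B(s,R)$, with $s\in F$ and $R>0$, is \emph{heavy} if
\begin{equation}\label{eq:heavy}
 \mu(B(s,R))\ge\eta^2\,W_+(s,R)^2\,R^d.
\end{equation}
All sufficiently small balls around a given point are heavy. The radii of heavy balls are bounded, and \eqref{eq:heavy} is a closed condition on $(s,R)$. So we can define
\begin{equation}
 \tau(t)=\max\left\{R-\|s-t\|:\ B(s,R)\text{ is heavy}\right\}>0.
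\end{equation}
The function $\tau$ is $1$-Lipschitz. If the maximum is attained at $(s,R)$, then $R\le\tau(s)\le\tau(t)+\|s-t\|=R$. Therefore,
\begin{equation}\label{eq:cover}
 \text{$F$ is covered by heavy balls of the form $B(s,\tau(s))$.}
\end{equation}

\begin{lemma}\label{lem:depth}
If $t\in F$ and $r\ge\tau(t)$, then $W(t,r)>0$ and $\Theta(t,r)\le\eta W(t,r)^2$. Consequently,
\begin{equation}\label{eq:slow}
 D(t,yr)\ge D(t,r)-\eta\log y\qquad\text{for all }y\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Let $r_0$ be the largest $r$ with $\Theta(t,r)\ge\eta W_+(t,r)^2$. Equality holds at $r_0$, and so $W(t,r_0)>0$. For $R\ge r_0$ we have $R\,\partial_RW\le W/4$, and hence $W(t,R)\le W(t,r_0)(R/r_0)^{1/4}$. Suppose that no ball $B(t,R)$ with $R\ge r_0$ is heavy. Then
\begin{align*}
 \Theta(t,r_0)&\le d(d+1)\,r_0\int_{r_0}^\infty\frac{\mu(B(t,R))}{R^{d+2}}\,dR\\
 &\le2d(d+1)\,\eta^2\,W(t,r_0)^2<\eta W(t,r_0)^2,
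\end{align*}
which is a contradiction. Thus $r_0\le\tau(t)$, and this proves the first assertion. The second follows because $-r\,\partial_rD=\Theta/W^2\le\eta$.
\end{proof}

For integers $i\ge2$ define
\[
 F_i=\{s\in F:\ D(s,\tau(s))\ge i-2\},\qquad
 \rho_i(s)=\min\{r\ge\tau(s):\ D(s,r)\le i\}.
\]
Then
\begin{equation}\label{eq:rho}
 i-2\le D(s,\rho_i(s))\le i\qquad\text{for all }s\in F_i.
\end{equation}

\subsection{Step 3}
We now introduce the local time at the $i$th resolution, and the event that it is small up to the $j$th resolution:
\begin{equation}
 l_i=\int_{F_i}\phi_{\rho_i(s)}(X(s)-x)\,\mu(ds),\qquad
 \Omega_j=\left\{l_i\le i^{-3}\text{ for all }2\le i\le j\right\}.
\end{equation}
Here $\Omega_1$ is the sure event.

\begin{lemma}\label{lem:fail}
Let $q>0$ and $j\ge1$. If $t\in F$, $r\ge\tau(t)$, and $D(t,r)\ge j-1$, then
\begin{equation}
 \E\left[\phi_r(X(t)-x)\,;\,\Omega_j\right]\le A\,\s^{-d}j^{-q}.
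\end{equation}
\end{lemma}

\begin{proof}
The left side is at most $\s^{-d}$, so we may assume that $j$ is large. Let $n=\lfloor j/3\rfloor$. For $n\le i\le2n$ define $r_i>r$ by $D(t,r_i)=i$. For $n<i\le2n$ consider the annulus
\[
 N_i=\{s\in F:\ r_i<\|s-t\|\le r_{i-1}\}.
\]
By \eqref{eq:slow}, $r_{i-1}/r_i\ge e^{1/\eta}>2$. So a shell around $t$ meets at most two of these annuli. We establish three further properties.

First, let $s\in N_i$ and $u=\|s-t\|$. Then $\tau(s)\le\tau(t)+u\le2u$. By \eqref{eq:move} and \eqref{eq:slow},
\[
 i\ge D(t,u)\ge D(s,2u)\ge D(t,3u)\ge i-2.
\]
It follows that
\begin{equation}\label{eq:N1}
 N_i\subseteq F_i,\qquad\text{and}\qquad\rho_i(s)\le2\|s-t\|\ \text{ for }s\in N_i.
\end{equation}

Second, still with $u=\|s-t\|$,
\[
 \frac1{i(i-1)}=W(t,r_{i-1})-W(t,r_i)=\int\left[(u+r_i)^{-d}-(u+r_{i-1})^{-d}\right]\mu(ds).
\]
The region $u\le r_i$ contributes at most $2\Theta(t,r_i)$. On the region $u>r_{i-1}$ the integrand is at most $d\,r_{i-1}u^{-d-1}$, so that region contributes at most $2^{d+1}\Theta(t,r_{i-1})$. By Lemma~\ref{lem:depth} and the choice of $\eta$, the two regions account for at most half of the total. Hence
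\begin{equation}\label{eq:N2}
 \int_{N_i}\|s-t\|^{-d}\,\mu(ds)\ge\frac1{8n^2}.
\end{equation}

Third, fix $c\in F$. Among the atoms of $\mu$ in $N_i$, let $s_0$ minimize $\|s-c\|+\rho_i(s)$. Write $\rho_0=\rho_i(s_0)$ and $R=r_{i-1}$. Every atom $s\in N_i$ satisfies
\[
 \|s-s_0\|+\rho_0\le2\left(\|s-c\|+\rho_i(s)\right),\qquad\|s-s_0\|+\rho_0\le4R.
\]
The second inequality gives $(\|s-s_0\|+8R)^{-d}\le\frac12(\|s-s_0\|+\rho_0)^{-d}$. Moreover, $D(s_0,8R)\ge D(t,9R)\ge i-2$ and $D(s_0,\rho_0)\le i$. Therefore,
\begin{equation}\label{eq:N3}\begin{split}
 \int_{N_i}\frac{\mu(ds)}{(\|s-c\|+\rho_i(s))^d}
 &\le2^{d+1}\left[W(s_0,8R)-W(s_0,\rho_0)\right]\\
 &\le2^{d+1}\Big(\frac1{i-2}-\frac1i\Big)\le\frac{2^{d+3}}{n^2}.
\end{split}\end{equation}

Let $\nu$ be the restriction of $2^{-d-4}n^2\mu$ to $\bigcup_iN_i$, and let $\rho=\rho_i$ on $N_i$. By \eqref{eq:N3}, the hypotheses of Proposition~\ref{pr:moment} hold. By \eqref{eq:N1} and \eqref{eq:N2}, $\overline L\ge n/A$. On $\Omega_j$, however, \eqref{eq:N1} gives
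\[
 L\le n^2\sum_{n<i\le2n}l_i\le1.
\]
For large $j$ we thus have $|L-\overline L|\ge n/A$ on $\Omega_j$. Proposition~\ref{pr:moment} yields $\E[\phi_r(X(t)-x);\Omega_j]\le A\s^{-d}n^{-p\beta}$. Choose an even $p\ge q/\beta$.
\end{proof}

\subsection{Step 4}
Let $\Omega_\infty=\bigcap_j\Omega_j$. We decompose its complement according to the first $i$ with $l_i>i^{-3}$. Markov's inequality, \eqref{eq:rho}, and Lemma~\ref{lem:fail} with $q=5$ give
\begin{equation}\label{eq:outside}\begin{split}
 \P(\Omega_\infty^c)&\le\sum_{i\ge2}i^3\,\E[l_i\,;\Omega_{i-1}]\\
 &=\sum_{i\ge2}i^3\int_{F_i}\E\left[\phi_{\rho_i(s)}(X(s)-x)\,;\Omega_{i-1}\right]\mu(ds)
 \le A\s^{-d}\mu(F).
\end{split}\end{equation}

It remains to consider hits on $\Omega_\infty$. By \eqref{eq:cover} and the $5r$-covering lemma, there are countably many disjoint heavy balls $B(s,R)$, each with $R=\tau(s)$, such that the balls $B(s,5R)$ cover $F$. Fix one of them, and let $j=\lceil D(s,R)\rceil$. For $u\ge0$,
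\[
 \1_{\{|X(s)-x|\le uR\}}\le(2\pi)^{d/2}R^de^{u^2/2}\,\phi_R(X(s)-x).
\]
Lemmas~\ref{lem:fail} and~\ref{lem:ball} therefore show that
\[
 \P\left(\{x\in X(B(s,5R))\}\cap\Omega_\infty\right)
 \le A\,(R/\s)^d\left(e^{u^2/2}j^{-q}+e^{-u^2/A_0}\right),
\]
where $A_0$ is the constant of Lemma~\ref{lem:ball} and does not depend on $q$. Take $u^2=2A_0\log j$ and $q=A_0+2$. The right side becomes $A(R/\s)^dj^{-2}$. By \eqref{eq:heavy}, this is at most $A\s^{-d}\mu(B(s,R))$. Sum over the disjoint balls and add \eqref{eq:outside}. This proves \eqref{eq:goal}, and with it both theorems.\qed

\section{Proof of Theorem \ref{th:interior}}

A high moment of a high-frequency part of the local time can be large only if many values of $X$ satisfy an approximate linear relation with coefficients of comparable size. We will show that such relations are extremely rare. Constants in this section may depend on $X$ and $F$.

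\subsection{Choice of the Measure}
We use Frostman's lemma in metric spaces (Howroyd, 1995). After passing to a subset, we may assume that $F$ is compact and carries a probability measure $\mu_0$ with $\mu_0(B(s,r))\le Ar^{\alpha_0}$ for some $\alpha_0>d$. By scaling, we may also assume that $\operatorname{diam}F<1$.

Form a tree whose $m$th generation is a maximal $2^{-m}$-separated subset of $F$. Each vertex of generation $m+1$ is given a parent within distance $2^{-m}$. By doubling, the number of children is bounded. A ray $(q^m)_{m\ge0}$ converges to an \emph{endpoint} $w\in F$, and $\|w-q^m\|\le2^{1-m}$. By K\"onig's lemma every point of $F$ is an endpoint. So $\mu_0$ is the law of the endpoint of a random ray. That ray passes through any given vertex of generation $m$ with probability at most $A2^{-\alpha_0m}$.

Fix $\alpha\in(d,\alpha_0)$. At each vertex, delete the children whose conditional probability is less than $a_0$, and renormalize. If $a_0\in(0,1)$ is small enough, the new random ray passes through any vertex of generation $m$ with probability at most $A2^{-\alpha m}$. From now on, vertices and rays belong to the pruned tree. Let $\mu$ be the law of the new endpoint, and let $\mu_q$ be its law given that the ray passes through $q$.

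By doubling, $\mu(B(s,r))\le Ar^\alpha$. Hence \eqref{eq:subspace} and \eqref{eq:gram} imply that for every $N\ge1$,
\begin{equation}\label{eq:det}
 \int\Delta(w_1,\ldots,w_N)^{-b/2}\,d\mu^N<\infty\qquad\text{for all }b\in(0,\alpha).
\end{equation}

Given an integer $p\ge1$ and $a_p>0$, call a vertex $q$ of generation $m$ \emph{rich} if
\[
 \mu_q\{w:\ \dist(w,V)\ge a_p2^{-m}\}\ge a_p
\]
for every affine subspace $V$ of dimension less than $p$.

\begin{lemma}\label{lem:rich}
There is $\theta\in(0,1)$, independent of $p$, with the following property. For every $p$ we can choose $a_p$ so that, for all large $M$, every ray has at least $2\theta M$ rich vertices in generations less than $M$.
\end{lemma}

\begin{proof}
Call a vertex a \emph{fork} if it has at least two children. If a ray has $k$ forks before generation $M$, then $a_0^k\le A2^{-\alpha M}$. So $k\ge4\theta M$ for large $M$, where $\theta$ depends only on $\alpha$ and $a_0$.

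Fix $\ell\ge1$, and let $k_m\le\ell$ be the number of forks of the ray in generations $[m,m+\ell)$. For large $M$ we have $\sum_{m<M}k_m\ge3\theta\ell M$. Hence $k_m\ge\theta\ell$ for at least $2\theta M$ values of $m<M$. For such $m$, the vertex $q^m$ has at least $\theta\ell$ descendants in generation $m+\ell$. Each has conditional probability at least $a_0^\ell$.

Given $V$, take the $N_p$ centers of Proposition~\ref{pr:centers}. By doubling, at most $A(K)N_p$ vertices of generation $m+\ell$ lie within $3\cdot2^{-m-\ell}$ of a center. Choose $\ell$ with $\theta\ell>A(K)N_p$. Then some descendant of $q^m$ is not among those vertices. All endpoints through that descendant are at distance at least $2^{-m-\ell-2}$ from $V$. Take $a_p=\min(a_0^\ell,2^{-\ell-2})$.
\end{proof}

\subsection{Anticoncentration at One Scale}
Let $V$ be a finite-dimensional linear subspace, and write $P^\perp=\mathrm{Id}-P_V$. Call a vertex $q$ of generation $m$ \emph{$V$-good} if it is rich and
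\begin{equation}\label{eq:good}
 \|P_V(u-u')\|\le\e_p2^{-m}\qquad\text{for all endpoints $u,u'$ through $q$}.
\end{equation}
The small constant $\e_p$ depends only on $p$ and $a_p$, and is fixed in the next proof.

Along any ray, \eqref{eq:good} fails at a number of generations that is bounded in terms of $p$ and $\dim V$. Indeed, let $w$ be the endpoint of the ray. A failure at generation $m$ produces $u\in F$ with $\|P_V(u-w)\|>\e_p2^{-m-1}$ and $\|u-w\|\le2^{2-m}$. So some shell around $w$, whose index is within a bounded distance of $m$, is $(\e_p/8)$-aligned with $V$. Now apply Lemma~\ref{lem:shells}.

The next lemma uses the Fourier method of Esseen and Hal\'asz; see Hal\'asz (1977).

\begin{lemma}\label{lem:LO}
Let $q_1,\ldots,q_N$ be vertices of generation $m$, and let $w_a$ be independent with laws $\mu_{q_a}$. Let $c\in\R^N$. Suppose that for $k$ of the indices, $q_a$ is $V$-good and $1\le|c_a|\le4\sqrt d$. Then
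\[
 \P\Big\{\Big\|P^\perp\sum_ac_aw_a\Big\|\le2^{-m}\Big\}\le A_p\,k^{-p/2},
\]
where $A_p$ does not depend on $N$, $V$, $m$, or $k$.
\end{lemma}

\begin{proof}
Let $g$ be a continuous centered Gaussian field on $F$ with covariance $4^m\langle P^\perp u,P^\perp u'\rangle$. Put $\chi_a=\int e^{ic_ag(u)}\mu_{q_a}(du)$. The probability in question is at most
\[
 e^{1/2}\,\E\exp\Big(-\frac{4^m}2\Big\|P^\perp\sum_ac_aw_a\Big\|^2\Big)=e^{1/2}\,\E_g\prod_a\chi_a.
\]
By H\"older's inequality, it suffices to show that $\E_g|\chi_a|^k\le A_pk^{-p/2}$ for each of the $k$ special indices.

Let $u_0,\ldots,u_p$ be independent with law $\mu_{q_a}$, and set $Y_i=c_a(g(u_i)-g(u_0))$ for $1\le i\le p$. Let $\Xi$ be the event that each $u_i$, $i\ge1$, is at distance at least $a_p2^{-m}$ from the affine span of its predecessors. By richness, $\P(\Xi)\ge a_p^p$. For fixed $g$,
\[
 1-|\chi_a|^2=\frac1p\,\E_u\sum_{i=1}^p(1-\cos Y_i)
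 \ge\frac{a_p^p}{p}\,\E_u\Big[\sum_{i=1}^p(1-\cos Y_i)\,\Big|\,\Xi\Big].
\]
Since $|\chi_a|^k\le\exp(-k(1-|\chi_a|^2)/2)$, Jensen's inequality gives
\begin{equation}\label{eq:chi}
 \E_g|\chi_a|^k\le\sup_{u\in\Xi}\,\E_g\exp\Big(-\frac{k\,a_p^p}{2p}\sum_{i=1}^p(1-\cos Y_i)\Big).
\end{equation}
On $\Xi$, the vectors $2^m(u_i-u_0)$ have norm at most $4$ and Gram determinant at least $a_p^{2p}$. If $\e_p$ is small enough, \eqref{eq:good} ensures that their images under $P^\perp$ have Gram determinant at least $a_p^{2p}/2$. The density of $(Y_1,\ldots,Y_p)$ is then at most $A_pe^{-|y|^2/A_p}$. Each of the $p$ integrations in \eqref{eq:chi} now contributes at most $A_pk^{-1/2}$.
\end{proof}

\subsection{Long Relations Are Rare}
For $n\ge1$ put $N=2dn$ and
\[
 \mathscr C=\left\{c\in\R^N:\ |c_a|\le4\sqrt d\text{ for all }a,\text{ and }|c_a|\ge1\text{ for }a\le n\right\}.
\]
We follow a sum of many independent points through many scales, as in Hochman (2014). The additional difficulty here is that the coefficients may depend on the points.

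\begin{proposition}\label{pr:relations}
For every $b>0$ there is $n$ such that for all small $h>0$,
\begin{equation}\label{eq:relation}
 \mu^N\Big\{w:\ \Big\|\sum_ac_aw_a\Big\|\le h\text{ for some }c\in\mathscr C\Big\}\le h^b.
\end{equation}
\end{proposition}

\begin{proof}
We will choose $p$ in terms of $b$ and $\theta$, and then $n$ in terms of $p$. Take $N$ independent rays $(q_a^m)_{m\ge0}$ with endpoints $w_a$. Let $\F_m$ be generated by their vertices up to generation $m$. With $\Lambda=8\sqrt d\,N$ we have
\begin{equation}\label{eq:tail}
 \Big\|\sum_ac_a(w_a-q_a^m)\Big\|\le\Lambda2^{-m}\qquad\text{for all }c\in\mathscr C.
\end{equation}

\emph{Choice of scales.} Let $M$ be the largest power of two with $2^{-M}\ge h$. Call a generation \emph{crowded} if at least $\theta n$ of the first $n$ rays have a rich vertex there. By Lemma~\ref{lem:rich}, at least $\theta M$ generations below $M$ are crowded. The blocks $[m_0,2m_0)$, with $m_0\in\{M/2,M/4,\ldots\}$ and $m_0\ge\theta M/4$, cover $[\theta M/2,M)$. So one of them contains at least $\theta m_0/2$ crowded generations. The number of these blocks is bounded in terms of $\theta$.

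It therefore suffices to fix one such $m_0$ and to bound the probability of the following event $\mathscr R$: the relation in \eqref{eq:relation} holds, and $[m_0,2m_0)$ contains at least $\theta m_0/2$ crowded generations. Put $h_0=2^{-m_0}$. Then
\begin{equation}\label{eq:m0}
 h\le h_0^2,\qquad m_0\ge(\theta/8)\log_2(1/h).
\end{equation}

\emph{Freezing the coefficients.} Let $V=\operatorname{span}(q_1^{m_0},\ldots,q_N^{m_0})$. Let $\Gamma$ be a maximal $h_0$-separated subset, in the supremum norm, of
\[
 \Big\{c\in\mathscr C:\ \Big\|\sum_ac_aq_a^{m_0}\Big\|\le2\Lambda h_0\Big\}.
\]
Both $V$ and $\Gamma$ are $\F_{m_0}$-measurable. The open cubes of side $h_0$ centered at the points of $\Gamma$ are disjoint. They lie in an ellipsoid $\{c:\|\sum_ac_aw_a\|\le A_Nh_0\}$, whose volume is at most $A_Nh_0^N\Delta(w)^{-1/2}$. Hence $\#\Gamma\le A_N\Delta(w)^{-1/2}$. Since $\alpha>1$, \eqref{eq:det} gives
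\begin{equation}\label{eq:net}
 \E[\#\Gamma]\le A_N.
\end{equation}

Suppose that $c$ satisfies the relation in \eqref{eq:relation}. By \eqref{eq:tail}, some $c'\in\Gamma$ is within $h_0$ of $c$. Because $P^\perp q_a^{m_0}=0$,
\begin{equation}\label{eq:frozen}
 \Big\|P^\perp\sum_ac_a'w_a\Big\|\le h+\sum_a|c_a'-c_a|\,\|w_a-q_a^{m_0}\|\le\Lambda h_0^2.
\end{equation}
Thus a coefficient vector that is known at scale $h_0$ constrains the rays down to scale $h_0^2$.

\emph{Iteration.} Condition on $\F_{m_0}$ and fix $c'\in\Gamma$. Let $\ell=\lceil\log_2(4\Lambda)\rceil$. For $m_0\le m\le2m_0-\ell$, let $E_m\in\F_{m+\ell}$ be the event that
\begin{itemize}
\item at least $\theta n$ of $q_1^m,\ldots,q_n^m$ are $V$-good; and
\item $\|P^\perp\sum_ac_a'q_a^{m+\ell}\|\le2^{-m-1}$.
\end{itemize}
The first condition is $\F_m$-measurable. By \eqref{eq:tail}, the second implies $\|P^\perp\sum_ac_a'w_a\|\le2^{-m}$. Since $2^\ell\le128\,d^{3/2}n$, Lemma~\ref{lem:LO} shows that
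\begin{equation}\label{eq:Em}
 \P(E_m\mid\F_m)\le A_p(\theta n)^{-p/2}\le2^{-\ell p/4},
\end{equation}
provided that $n$ is large in terms of $p$.

On the other hand, \eqref{eq:frozen} and \eqref{eq:tail} imply the second condition for every $m$ in this range. The first condition holds at all crowded generations, apart from a number of them that is bounded independently of $h$. So if $h$ is small, $\mathscr R$ and \eqref{eq:frozen} together force $E_m$ to occur for at least $\theta m_0/4$ values of $m$. At least $\theta m_0/(4\ell)$ of these values are congruent modulo $\ell$. There are at most $2^{m_0}$ possible sets of such values. For each set, \eqref{eq:Em} and successive conditioning bound the probability by $2^{-\theta pm_0/16}$.

Summing over $c'\in\Gamma$ and using \eqref{eq:net}, we obtain
\[
 \P(\mathscr R)\le A_N\,2^{m_0(1-\theta p/16)}.
\]
Recall that $\theta$ does not depend on $p$. In view of \eqref{eq:m0}, a large choice of $p$ finishes the proof.
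\end{proof}

\subsection{Continuity of the Local Time}
Let $(\psi_k)_{k\ge0}$ be a standard Littlewood--Paley family of real Schwartz functions on $\R^d$. Thus $\sum_k\widehat\psi_k=1$, and for $k\ge1$ the function $\widehat\psi_k$ is a dilate of a fixed function and is supported in $\{R/2\le|\xi|\le2R\}$, where $R=2^k$. Define
\[
 f_k(x)=\int\psi_k(x-X(w))\,\mu(dw).
\]
Then $\sum_kf_k=\mu\circ X^{-1}$ in the sense of distributions. For $k\ge1$ and $N=2dn$, Fourier inversion gives
\begin{equation}
 \E\left[f_k(x)^N\right]\le A_N\int\mu^N(dw)\int_{\{R/2\le|\xi_a|\le2R,\ 1\le a\le N\}}e^{-Q(\xi)/2}\,d\xi,
\end{equation}
where $Q(\xi)=\sum_{i=1}^d\|\sum_a\xi_{a,i}w_a\|^2$.

The inner integral is always at most $A_N\Delta(w)^{-d/2}$. If $Q>R$ on the whole domain, it is at most $A_Ne^{-R/4}\Delta(w)^{-d/2}$. Suppose instead that $Q(\xi)\le R$ for some $\xi$ in the domain. There is a coordinate $i$ such that $|\xi_{a,i}|\ge R/(2\sqrt d)$ for at least $n$ indices $a$. Up to a permutation of the indices, $c_a=2\sqrt d\,\xi_{a,i}/R$ then defines an element of $\mathscr C$ with $\|\sum_ac_aw_a\|\le2\sqrt{d/R}$.

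We now combine Proposition~\ref{pr:relations}, H\"older's inequality, and \eqref{eq:det} with an exponent in $(d,\alpha)$. This shows that $n$ can be chosen so that
\begin{equation}\label{eq:LP}
 \sup_{x\in\R^d}\E\left[f_k(x)^N\right]\le A\,R^{-d(d+3)-2}\qquad\text{for all }k\ge1.
\end{equation}

Take a grid of mesh $R^{-d-2}$ in $\{|x|\le2R\}$. It has $O(R^{d(d+3)})$ points. By \eqref{eq:LP} and the Borel--Cantelli lemma, almost surely $|f_k|\le R^{-1/N}$ on the grid for all large $k$. The deterministic bound $|\nabla f_k|\le AR^{d+1}$ extends this estimate, up to a constant, to $\{|x|\le R\}$. Outside that ball, $|f_k|\le A/R$ for large $k$, because $X(F)$ is bounded and $\psi_k$ decays rapidly. Hence
\[
 \|f_k\|_\infty=O(2^{-k/N})\qquad\text{a.s.}
\]
So $\sum_kf_k$ converges uniformly to a density $l_\mu$ of $\mu\circ X^{-1}$. By Bernstein's inequality, $l_\mu$ is H\"older continuous of order $1/N$. It integrates to one and vanishes off the compact set $X(F)$. Thus $\{l_\mu>0\}$ is a nonempty open subset of $X(F)$.\qed

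\section{Final Remarks}

Capacity and dimension depend only on the bi-Lipschitz class of $\delta$, whereas $\omega$ does not. Two classical examples show that the theorems are not stable under bi-Lipschitz changes of $\delta$. In both, $d=1$ and $X(t)=Z\cdot t$ for $t\in\R^2$, where $Z$ is standard normal, so that $\delta$ is the Euclidean distance. The index sets are bi-Lipschitz equivalent to ultrametric spaces. An ultrametric is the canonical metric of a tree-indexed Gaussian field, and that field satisfies Proposition~\ref{pr:examples}(1).

\subsection{Interior Points}
Let $C$ be the middle-thirds Cantor set, let $T=C\times C$, and let $\mu$ be the natural measure on $T$. Let $E$ be a Besicovitch set, that is, a Lebesgue-null Borel set that contains a line in every direction. By Fubini's theorem, some translate of $E+\Q^2$ is $\mu$-null. Choose a compact set $F\subset T$ with $\mu(F)>0$ that avoids this translate. Then $\dimh F=\log4/\log3>1$. But $F$ misses a dense family of lines in every direction, so $X(F)$ never has interior points.

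\subsection{Volume}
Let $E_n$ be the union of the $4^n$ squares of side $4^{-n}$ in the $n$th stage of the four-corner Cantor set. Bateman and Volberg (2010) proved that the mean length of its projections is at least $A^{-1}n^{-1}\log n$. In each square place two separated similar copies of $C\times C$, one of them turned through $45^\circ$, always in the same pattern. Call the result $T_n$. These sets are bi-Lipschitz equivalent to ultrametric spaces, uniformly in $n$.

Since $C+uC$ is an interval for $\frac13\le|u|\le3$, every projection of the pattern fills a fixed fraction of the projection of its square. By Vitali's lemma, $\E[\lambda_1(X(T_n))]\ge A^{-1}n^{-1}\log n$. On the other hand, each of the first $n$ generations contributes at least a constant to the energy of any probability measure on $E_n$. Hence $\C(T_n)\le A/n$, and the upper bound of Theorem~\ref{th:volume} fails by a factor of $\log n$.

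\subsection{Doubling and the Rate}
The constant in Theorem~\ref{th:volume} must depend on the doubling constant. Join $n$ independent linear Brownian motions on $[0,1]$ at time zero. Then $\delta^2$ is a metric and $\C(T)\le\sqrt2$, while the mean length of the image is of order $\sqrt{\log n}$.

The rate in \eqref{eq:three} was needed to obtain a power of $n$ in Proposition~\ref{pr:moment}. We do not know whether Theorems~\ref{th:volume} and~\ref{th:level} remain true, as Theorem~\ref{th:interior} does, under the sole assumption that $\omega(y)\to0$.

\end{document}
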